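\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Kb}{\overline K}
\newcommand{\Pj}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\hh}{\hat h}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\BB}{\mathcal B}
\newcommand{\VV}{\mathcal V}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Rat}{Rat}

\title[Bifurcations and eventual stability]{Bifurcations and eventual stability for rational maps over function fields}
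\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a non-isotrivial rational map over a function field of characteristic zero which is not a Latt\`es map, and let $\alpha$ be a non-periodic point. We prove that the number of irreducible factors of $f^n(z)-\alpha$ is bounded independently of $n$. For Latt\`es maps we determine exactly when this fails. This settles the eventual stability conjecture of Jones and Levy over these fields. The proof uses equilibrium webs to turn bifurcations into ramification, and height estimates to turn ramification into irreducibility.
\end{abstract}

\maketitle

{\small\noindent\emph{Key Words}: arithmetic dynamics, eventual stability, equilibrium webs, bifurcations, canonical heights.}

\section{Introduction}

\subsection{Definitions and main result}

The Galois theory of iterates goes back to the work of Odoni \cite{Od} in the 1980's. Given a rational map $f$ of degree $d\ge2$ over a field $K$ and a point $\alpha\in\Pj^1(K)$, it studies the action of the Galois group of $K$ on the solutions of $f^n(z)=\alpha$. The first question is how many orbits there are. Jones and Levy \cite[Conjecture 1.2]{JL} conjectured that their number stays bounded as soon as $\alpha$ is not periodic, when $K$ is a number field, or when $K$ is a function field and $f$ is not isotrivial. This property is called \emph{eventual stability}. It controls integral points in backward orbits \cite{So}, and it is a hypothesis in finite index theorems for iterated Galois groups such as \cite{BT}.

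To our knowledge, the conjecture was known only for special classes of maps. Eisenstein-type arguments apply when $f$ has a suitable reduction at some place \cite{HJM,JL}. Over function fields, Bridy, Doyle, Ghioca, Hsia and Tucker \cite{BDGHT} treated the polynomials $z^q+c$ with $q$ a prime power, and Bridy and Tucker \cite{BT} treated certain cubic polynomials.

Here we treat all rational maps over function fields of characteristic zero. The terms used in the statement are defined just after it.

\begin{thm}\label{main}
Let $K$ be a finitely generated extension of a field $\kk$ of characteristic zero. Let $f\in K(z)$ be a rational map of degree $d\ge2$ which is neither isotrivial nor a Latt\`es map, and let $\alpha\in\Pj^1(K)$. The following properties are equivalent:
\begin{enumerate}
\item[(A)] $\alpha$ is not periodic,
\item[(B)] the pair $(f,\alpha)$ is eventually stable over $K$,
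\item[(C)] there is $c>0$ such that $[K(x):K]\ge c\,d^n$ for all $n$ and all $x\in f^{-n}(\alpha)$,
\item[(D)] along every backward orbit $(x_n)$ of $\alpha$, one has $[K(x_{n+1}):K(x_n)]=d$ for all large $n$.
\end{enumerate}
\end{thm}

The content of the theorem is the implication (A)$\Rightarrow$(B). We write $f^{n*}\alpha$ for the divisor of degree $d^n$ defined by $f^n(z)=\alpha$.

\begin{defn}
The pair $(f,\alpha)$ is \emph{eventually stable} over $K$ if the number of $K$-irreducible factors of $f^{n*}\alpha$, counted with multiplicity, is bounded. A \emph{backward orbit} of $\alpha$ is a sequence in $\Pj^1(\Kb)$ with $x_0=\alpha$ and $f(x_{n+1})=x_n$. A point is \emph{postcritical} if it equals $f^j(c)$ for some critical point $c$ and some $j\ge1$.
\end{defn}

\begin{defn}
The map $f$ is \emph{isotrivial} if it is conjugate over $\Kb$ to a map with coefficients in $\overline\kk$. It is a \emph{Latt\`es map} if it is, over $\Kb$, a finite quotient of an affine self-map of an elliptic curve.
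\end{defn}

Latt\`es maps must be excluded. For the map induced by multiplication by $6$, the image of a point of order $2$ is neither periodic nor eventually stable. Proposition \ref{lattes} lists all such exceptions.

With $\kk=\Q$, the theorem covers every non-Latt\`es map with transcendental moduli over a finitely generated field. With $K=\C(B)$, it says that in a one-parameter algebraic family the iterated preimages of a non-periodic marked point form a bounded number of irreducible curves. Applying it to the finitely many non-periodic preimages of the points of period $p$, after a base change, gives the following.

\begin{cor}
Consider a one-parameter algebraic family of complex rational maps which is neither isotrivial nor Latt\`es, and fix $p\ge1$. The number of horizontal irreducible curves of points with period $p$ and exact preperiod $n$ is bounded independently of $n$.
\end{cor}

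\subsection{Outline of the proof and further results}

A specialization reduces the problem to $K=\Qb(B)$, where $B$ is a curve. Fix a backward orbit and set $L_n=K(x_n)$ and $D_n=[L_n:K]$. The difficulty is that $D_n$ could a priori be tiny compared with $d^n$, so that statements about most preimages of $\alpha$ say nothing about $x_n$. The proof has three steps.

The first step uses the central idea of Berteloot, Bianchi and Dupont \cite{BBD}. They replace holomorphic motions by invariant measures on a space of holomorphic graphs, called equilibrium webs. They obtain webs from the pull-backs of one graph, and they use them to detect stability. We run this construction on a single Galois orbit of pull-backs. Since the family bifurcates, it follows that the ramification $\delta(L_n)$ of $L_n/K$, divided by the degree, tends to infinity (Proposition \ref{ramifies}). This conclusion is a special case of a recent theorem of Ji and Xie \cite{JX}, who also combine webs with arithmetic equidistribution. We include a short proof adapted to preimages.

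The second step converts ramification into degree. Let $\rho_l$ be the normalized ramification of $L_{l+1}/L_l$ away from the places of bad reduction. We prove that
\begin{equation}\label{eqgrowth}
\frac{D_{l+k}}{D_l}\ \ge\ c\,\rho_l\,d^k\qquad\text{whenever } D_l>d^{6k}.
\end{equation}
Ramification at level $l$ comes from collisions between $x_{l+k}$ and its conjugates, and each conjugate can only produce $O(d^{-k})$ collisions. One ramified level therefore forces almost maximal growth for a long time. This yields a run of levels of degree exactly $d$ which is much longer than $\log\delta(L_l)$.

The third step shows that such a run never ends. It relies on Yamanoi's theorem \cite{Ya} and gives a criterion which is uniform in the base point.

\begin{thm}\label{criterion}
Let $K=\Qb(B)$ and let $f\in K(z)$ be a map of degree $d\ge2$, neither isotrivial nor Latt\`es, whose critical points are defined over $K$. There is $A>0$ with the following property. Let $L/K$ be a finite extension, let $\beta\in\Pj^1(L)$ be a point which is not postcritical, and suppose that
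\[d^m\ge A\,\big(1+\delta(L)+h(\beta)\big).\]
If $f^{m*}\beta$ is irreducible over $L$, then $f^{n*}\beta$ is irreducible over $L$ for every $n$.
\end{thm}

These steps occupy Sections \ref{secweb}, \ref{secgrowth} and \ref{secpersist}. Section \ref{seclattes} deals with Latt\`es maps and the Appendix with specializations.

Two more ideas come from earlier work. The collision estimate is a quantitative form of the small section method behind equidistribution theorems \cite{SUZ}, and it uses a basis built from iterates in the manner of Baker \cite{Ba1}. The use of Yamanoi's theorem to find simple zeros along an orbit is due to Gratton, Nguyen and Tucker \cite{GNT}. Our bound on the number of factors is not effective, and we make no claim over number fields or in positive characteristic.

\section{Equilibrium webs and ramification}\label{secweb}

\subsection{Heights and ramification}\label{notation}

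Until the end of Subsection \ref{sscrit}, $K=\Qb(B)$, where $B$ is a smooth projective curve of genus $g$ over $\Qb\subset\C$, and $f$ is as in Theorem \ref{criterion}. The letter $C$ stands for positive constants which may change from line to line. Unless we say otherwise, they depend only on $B$, $f$, the set $\Sigma$ below, and $\alpha$ when a backward orbit is involved.

Let $L/K$ be finite. For a place $w$ of $L$ we set $|\cdot|_w=e^{-\ord_w}$, and $\|\cdot\|_w$ is the associated max norm. We write $\sum^*_w$ for $[L:K]^{-1}\sum_w$. The height of a non-zero vector $Y$ is $h(Y)=\sum^*_w\log\|Y\|_w$. This defines the height of a point of $\Pj^1$, of a polynomial, or of a linear form. For distinct $y,y'\in\Pj^1(L)$ with lifts $Y,Y'\in L^2$, put
\[i_w(y,y')=-\log\frac{|Y\wedge Y'|_w}{\|Y\|_w\|Y'\|_w}.\]
This integer is positive exactly when $y$ and $y'$ have the same reduction at $w$. The product formula gives
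\begin{equation}\label{bezout}
\ssum_w i_w(y,y')=h(y)+h(y').
\end{equation}

Fix a homogeneous lift $F$ of $f$ over $K$. Let $\Sigma\subset B$ be a finite set outside which $F$ has integral coefficients and unit resultant. We write $w\nmid\Sigma$ if $w$ does not lie above $\Sigma$. There are numbers $\theta_w\ge0$, zero for $w\nmid\Sigma$, with $\sum^*_w\theta_w\le C$ and
\begin{equation}\label{distortion}
e^{-\theta_w}\|F\|_w\|Y\|_w^d\le\|F(Y)\|_w\le\|F\|_w\|Y\|_w^d.
\end{equation}
The canonical height $\hh=\lim d^{-n}h\circ f^n$ satisfies $\hh\circ f=d\hh$ and $|\hh-h|\le C$; see \cite[Chapters 2 and 3]{Si}. We define
\[N(y,y')=\ssum_{w\nmid\Sigma}i_w(y,y'),\qquad \delta(L)=\ssum_w\big(e(w|K)-1\big),\]
where $e(w|K)$ is the ramification index. The \emph{collision number} $N(y,y')$ does not depend on the field $L$. The genus $g_L$ of $L$ satisfies $2g_L-2=[L:K](2g-2+\delta(L))$.

We also view $f$ as a holomorphic family $(f_\la)$ over $B(\C)\setminus\Sigma$, with Julia sets $J_\la$ and equilibrium measures $\mu_\la$.

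\begin{lem}\label{active}
The bifurcation locus of $(f_\la)$ is uncountable, and some critical point $c$ of $f$ has $\hh(c)>0$.
\end{lem}

\begin{proof}
A stable algebraic family is isotrivial or Latt\`es, by McMullen \cite{Mc}. So the bifurcation locus is not empty. It is the support of the Laplacian of the Lyapunov exponent \cite{De}, a continuous subharmonic function, so it is uncountable. As the family is not stable, some critical point is not preperiodic. For a non-isotrivial map, such a point has positive canonical height by Baker \cite{Ba2}.
\end{proof}

In the rest of this section and in the next one, $\alpha\in\Pj^1(K)$ is neither periodic nor postcritical and $(x_n)$ is a backward orbit of $\alpha$. We set $L_n=K(x_n)$, $D_n=[L_n:K]$ and
\[\rho_l=\ssum_{w\nmid\Sigma}\big(e(w|L_l)-1\big),\]
the sum being taken over places of $L_{l+1}$. Each point of $\Sigma$ contributes less than $1$ to $\delta(L_n)$. By multiplicativity of ramification indices,
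\begin{equation}\label{tower}
0\le\delta(L_n)-\sum_{l<n}\rho_l\le\#\Sigma.
\end{equation}

\subsection{Bounded ramification produces a web}

This subsection proves the following statement.

\begin{prop}\label{ramifies}
The sequence $\delta(L_n)$ tends to infinity.
\end{prop}

Let $U\subset B(\C)\setminus\Sigma$ be a disc. The space $\mathcal O(U,\Pj^1)$ carries the topology of local uniform convergence, the self-map $(\FF\gamma)(\la)=f_\la(\gamma(\la))$, and the evaluations $p_\la(\gamma)=\gamma(\la)$. Following \cite{BBD}, an \emph{equilibrium web} over $U$ is a compactly supported $\FF$-invariant probability measure $\MM$ on this space with $p_{\la*}\MM=\mu_\la$ for all $\la\in U$. The next lemma is the one-dimensional case of an argument in \cite[Section 2]{BBD}.

\begin{lem}\label{webstable}
If there is an equilibrium web over $U$, the family is stable on $U$.
\end{lem}

\begin{proof}
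We have $p_\la(\supp\MM)=J_\la$ for all $\la\in U$. Let $z_0$ be a repelling point of period $p$ for some $f_{\la_0}$, with local continuation $z(\la)$. Choose $\gamma\in\supp\MM$ with $\gamma(\la_0)=z_0$. The maps $\FF^{pj}\gamma$, $j\ge0$, are equicontinuous and equal to $z_0$ at $\la_0$. For $\la$ near $\la_0$, the $f_\la^p$-orbit of $\gamma(\la)$ thus never leaves a small neighbourhood of the repelling point $z(\la)$. Hence $\gamma=z$ near $\la_0$, and $\gamma$ is periodic over all of $U$. Since $\gamma(\la)\in J_\la$, its multiplier has modulus at least $1$ on $U$, hence larger than $1$ by the minimum principle. All repelling cycles therefore move holomorphically over $U$, which implies stability \cite{Ly,MSS}.
\end{proof}

We also need the equidistribution theorem of \cite{BR,CL,FRL}. Let $\varphi$ be a rational map of degree at least $2$ over a number field $k_1\subset\C$. If distinct points of $\Pj^1(\Qb)$ have canonical heights tending to $0$, the uniform measures on their $\Gal(\Qb/k_1)$-orbits converge to the equilibrium measure of $\varphi$.

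\begin{proof}[Proof of Proposition \ref{ramifies}]
The sequence is non-decreasing. Assume that it is bounded. Let $k_0$ be a number field over which $B$, $f$ and $\alpha$ are defined. Let $Z_n\subset B\times\Pj^1$ be the reduced curve given by the conjugates of $x_n$ over $k_0(B)$. Let $E_n$ be its degree over $B$, and $\pi_n:\widetilde Z_n\to B$ the projection from its normalization. The measures
\[\nu_n=\frac1{E_n}\sum_{z\in\widetilde Z_n(\C)}(\deg_z\pi_n-1)\,\delta_{\pi_n(z)}\]
increase with $n$. The geometric components of $Z_n$ are conjugate over $k_0$, so $\nu_n$ has mass $\delta(L_n)$. Hence $\nu=\lim\nu_n$ is finite. By Lemma \ref{active}, there is a small disc $U\Subset B(\C)\setminus\Sigma$ which meets the bifurcation locus and satisfies $\nu(U)\le1/4$.

Let $\GG_n$ be the set of $\gamma\in\mathcal O(U,\Pj^1)$ whose graph lies in $Z_n$. A connected covering of $U$ of degree $e\ge2$ has total ramification at least $e-1\ge e/2$. Therefore $\#\GG_n\ge E_n/2$.

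The family $\bigcup_n\GG_n$ is normal. Indeed, fix a holomorphic lift $\tilde\alpha$ of $\alpha$ to $\C^2\setminus\{0\}$ near $\overline U$. Since $U$ is simply connected, each $\gamma\in\GG_n$ has a holomorphic lift with $F_\la^n(\tilde\gamma(\la))=\tilde\alpha(\la)$. The Green function $G_\la$ of $F_\la$ satisfies $G_\la(\tilde\gamma)=d^{-n}G_\la(\tilde\alpha)$, and $G_\la-\log\|\cdot\|$ is bounded uniformly on $U$. So $\log\|\tilde\gamma\|$ is bounded independently of $n$ and $\gamma$.

Put $\MM_n=E_n^{-1}\sum_{\gamma\in\GG_n}\delta_\gamma$. The map $\FF$ sends $\GG_{n+1}$ into $\GG_n$ and is at most $E_{n+1}/E_n$ to one there. Thus $\FF_*\MM_{n+1}\le\MM_n$. The masses of the $\MM_n$ decrease to some $m\ge1/2$, and the mass of $\MM_n-\FF_*\MM_{n+1}$ tends to $0$. Any limit $\MM$ of the Ces\`aro averages of $(\MM_n)$ is therefore invariant, compactly supported and of mass $m$.

Let $\la\in U$ be an algebraic parameter at which $\alpha(\la)$ is not periodic. The fibre of $Z_n$ at $\la$ is a cycle of degree $E_n$, invariant under $\Gal(\Qb/k_0(\la))$ and supported in $f_\la^{-n}(\alpha(\la))$. These sets are pairwise disjoint, and their canonical heights tend to $0$. By equidistribution, the fibres divided by $E_n$ converge to $\mu_\la$. They dominate $p_{\la*}\MM_n$, so $p_{\la*}\MM\le\mu_\la$. Since $p_{\la*}\MM$ is invariant and $\mu_\la$ is ergodic, $p_{\la*}\MM=m\mu_\la$.

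Such parameters are dense in $U$ by Lemma \ref{nonperiodic}, and both sides are continuous in $\la$. So $\MM/m$ is an equilibrium web over $U$. By Lemma \ref{webstable}, this contradicts the choice of $U$.
\end{proof}

\section{From ramification to the growth of degrees}\label{secgrowth}

\subsection{Small points seldom collide}\label{sscollide}

For $k\ge1$, let $X_k\subset\Pj^1\times\Pj^1$ be the reduced curve
\[\frac{F^k(Y)\wedge F^k(Y')}{Y\wedge Y'}=0.\]
Let $X$ be a $K$-irreducible component of $X_k$. The two projections agree on $X$ after composition with $f^k$, so they have the same degree $n_X<d^k$.

Let $q\in\Pj^1(\Kb)$ and $e_q=\deg_qf^k$. In suitable formal coordinates at $q$ and $f^k(q)$, the map $f^k$ reads $u\mapsto u^{e_q}$. So $X_k$ has $e_q-1$ branches at $(q,q)$, namely $u'=\zeta u$ with $\zeta^{e_q}=1$ and $\zeta\ne1$. They are smooth and transverse to the diagonal. Let $\BB(X)$ be the set of all these branches, for all $q$, that lie in $X$. It has $2n_X$ elements, this being the intersection number of $X$ with the diagonal. Writing $(q_\xi,q_\xi)$ for the centre of $\xi\in\BB(X)$, we set
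\[s(X)=\frac1{n_X}\sum_{\xi\in\BB(X)}\hh(q_\xi).\]
Each $q_\xi$ is mapped to a critical point by some iterate, so $h(q_\xi)\le C$ and $s(X)\le C$.

\begin{prop}\label{collide}
Let $t\ge\max(k,2)$ be an integer and $T=d^t$. Let $(y,y')\in X(\Kb)$, with $y\ne y'$ and $[K(y):K]>2d^kT^2$. Then
\[N(y,y')\le s(X)+C\,\frac{d^k+t}{T}+2T\,\hh(y),\]
where $C$ does not depend on $k$, $t$ or $X$.
\end{prop}

The proof uses an auxiliary form. Write $n=n_X$ and consider
\[\Phi_{a,b}(Y,Y')=(Y_0')^{b}(Y_1')^{n-1-b}\prod_{i=0}^{2t-1}F^i(Y)_0^{a_i}\,F^i(Y)_1^{d-1-a_i},\]
for $0\le b<n$ and $0\le a_i<d$. These $nT^2$ forms have bidegree $(T^2-1,n-1)$. They are linearly independent on $X$. Indeed, the first $n$ powers of the second coordinate are a basis of $K(X)$ over the field $K(z)$ of the first one, and the products $\prod_i f^i(z)^{a_i}$ are a basis of $K(z)$ over $K(f^{2t}(z))$.

\begin{lem}\label{siegel}
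There is a non-zero $\phi\in K^{nT^2}$ with $h(\phi)\le Ts(X)+C(d^k+t)$ such that $\Phi=\sum\phi_{a,b}\Phi_{a,b}$ vanishes to order at least $T$ on every branch in $\BB(X)$.
\end{lem}

\begin{proof}
Conjugation by a constant M\"obius map changes no height and no constant. So we may assume that the points $q_\xi$ and $f^k(q_\xi)$ are different from $\infty$. Fix $\xi$ and write $q=q_\xi$, $e=e_q$, and
\[f^k(q+z)-f^k(q)=a_0z^e\,\frac{P(z)}{Q(z)},\qquad P(0)=Q(0)=1.\]
Here $Q$ is proportional to $F^k(q+z,1)_1$, and $z^eP$ is proportional to $F^k(q+z,1)\wedge F^k(q,1)$. Since $h(F^k)\le Cd^k$ and $h(q)\le C$, both have height at most $Cd^k$. Thus $R_w=\max(\|P\|_w,\|Q\|_w)\ge1$ satisfies $\sum^*_w\log R_w\le Cd^k$.

The branch $\xi$ is parametrized by $(q+z,q+\iota(z))$, where $\iota=u^{-1}\circ(\zeta u)$ and $u=z(P/Q)^{1/e}$. The series $1+\sum b_rz^r$ with $|b_r|_w\le R_w^r$ form a multiplicative group. It is stable under $e$-th roots, because the residue characteristic is zero. Multiplying these series by $z$ and by non-zero constants gives a group under composition. Hence the coefficients of $\iota$ satisfy $|\iota_r|_w\le R_w^{r}$.

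Say that a vector series $U=\sum U_rz^r$ has \emph{rate} $R$ at $w$ if $\|U_r\|_w\le\|U_0\|_wR^r$ for all $r$. By \eqref{distortion}, $F(U)$ then has rate $e^{\theta_w}R$. The series $U=(q+z,1)$ and $U'=(q+\iota(z),1)$ have rate $R_w$. The coefficient of $z^r$ in $\Phi_{a,b}(U,U')$ is therefore bounded at $w$ by
\[\|U_0\|_w^{n-1}\prod_{i<2t}\|F^i(U_0)\|_w^{d-1}\cdot\big(e^{2t\theta_w}R_w\big)^r.\]
For $r<T$, the vanishing of the coefficient of $z^r$ in $\Phi(U,U')$ is thus a linear condition on $\phi$ which is trivial or has height at most
\[(n-1)h(q)+(d-1)\sum_{i<2t}h(f^i(q))+Cr(d^k+t)\le T^2\hh(q)+CT(d^k+t).\]

There are $2nT$ conditions. Their solution space $W$ is Galois invariant, hence defined over $K$, and $\dim W\ge nT(T-2)$. The height of $W$ in Pl\"ucker coordinates equals that of its annihilator, so it is at most the sum of the heights of the conditions:
\[h(W)\le nT^3s(X)+CnT^2(d^k+t).\]
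The subbundle of $\mathcal O_B^{nT^2}$ with generic fibre $W$ has degree $-h(W)$. By Riemann--Roch, $W$ contains a non-zero vector of height at most $h(W)/\dim W+g$. As $T\ge4$ and $s(X)\le C$, this gives the stated bound.
\end{proof}

\begin{lem}\label{gain}
Let $(y,y')\in X(L)$ with $y\ne y'$. At every place $w$ of $L$,
\[|\Phi(Y,Y')|_w\le\|\phi\|_w\,\|Y'\|_w^{n-1}\prod_{i<2t}\|F^i(Y)\|_w^{d-1}.\]
If $w\nmid\Sigma$, the right-hand side may be multiplied by $e^{-Ti_w(y,y')}$.
\end{lem}

\begin{proof}
The first claim is the ultrametric inequality. Let $w$ lie above $v\notin\Sigma$. Scale so that $\phi$, $Y$ and $Y'$ have norm one. Then $\|F^i(Y)\|_w=1$, and $\Phi$ has integral coefficients at $v$.

Let $\widetilde X$ be the normalization of the closure of $X$ in $\Pj^1\times\Pj^1$ over the local ring $\mathcal O_v$. Consider on $\widetilde X$ the rational section $\psi=\Phi/(Y\wedge Y')^T$ of $\mathcal O(T^2-1-T,n-1-T)$. It has no horizontal pole, since $Y\wedge Y'$ has a simple zero on each branch in $\BB(X)$ and no other zero on the generic fibre. The reduction of $f^k$ is separable, so the diagonal is not a component of the reduction of $X_k$. Hence $\psi$ has no vertical pole either. By normality, $\psi$ is regular. After a finite extension, $(y,y')$ lifts to an integral point of $\widetilde X$. So $|\psi(Y,Y')|_w\le1$, which is the second claim.
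\end{proof}

\begin{proof}[Proof of Proposition \ref{collide}]
The form $\Phi$ is defined over $K$ and is not zero on $X$. It thus has at most $n(T^2-1)+n(n-1)\le2d^kT^2$ zeros on $X(\Kb)$, and they form a Galois invariant set. Hence $\Phi(Y,Y')\ne0$. The product formula and Lemma \ref{gain} give
\[T\,N(y,y')\le h(\phi)+(n-1)h(y')+(d-1)\sum_{i<2t}h(f^i(y)).\]
Since $f^k(y)=f^k(y')$, we have $\hh(y')=\hh(y)$. By Lemma \ref{siegel}, the right-hand side is at most $Ts(X)+C(d^k+t)+2T^2\hh(y)$.
\end{proof}

\subsection{A ramified level is followed by almost maximal growth}

We can now prove \eqref{eqgrowth}.

\begin{prop}\label{growth}
One has $\rho_l\le C$ for all $l$. If $k\ge1$ and $D_l>d^{6k}$, then $\rho_l\le C\,d^{-k}D_{l+k}/D_l$.
\end{prop}

\begin{proof}
Let $k\ge1$ and $y=x_{l+k}$. Let $S$ be the set of conjugates $y'$ of $y$ over $L_l$ with $f^{k-1}(y')\ne x_{l+1}$. We claim that
\begin{equation}\label{ramcoll}
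\rho_l\le\sum_{y'\in S}N(y,y').
\end{equation}
Let $\Omega$ be a finite Galois extension of $L_l$ containing $y$. Let $w\nmid\Sigma$ be a place of $\Omega$, with inertia group $I$ over $L_l$. The ramification indices over $L_l$ of the places induced on $L_{l+1}$ and $L_{l+k}$ are $e=\#(Ix_{l+1})$ and $e'=\#(Iy)$.

The reduction of $y$ at $w$ is a constant point $p$. If $y\neq p$, then $i_w(y,p)$ is a positive multiple of $e(w|L_{l+k})=\#I/e'$. As $I$ fixes $w$ and $p$, we get $i_w(y,y')\ge\#I/e'$ for all $y'\in Iy\setminus\{y\}$. Exactly $e'(1-1/e)$ points of $Iy$ belong to $S$. Hence
\[\sum_{y'\in S}i_w(y,y')\ge\#I\,(1-1/e)=e(w|L_{l+1})\,(e-1).\]
Summing over $w$ proves \eqref{ramcoll}.

The preimages of $\alpha$ have bounded height. So \eqref{ramcoll} with $k=1$ and \eqref{bezout} give $\rho_l\le C$.

Assume now that $D_l>d^{6k}$. Let $y'\in S$, and let $X$ be a component of $X_k$ through $(y,y')$. For each $\xi\in\BB(X)$, the point $f^{k-1}(q_\xi)$ is critical for $f$. Otherwise $f$ would be locally injective there, and the two projections composed with $f^{k-1}$ would agree on $\xi$, hence on $X$. It follows that $s(X)\le Cd^{-k}$.

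Apply Proposition \ref{collide} with $t=2k$. We have $[K(y):K]>d^{6k}\ge2d^kT^2$. Moreover $\hh(y)=d^{-l-k}\hh(\alpha)$ and $d^l\ge D_l>d^{6k}$. We obtain $N(y,y')\le Cd^{-k}$. Since $\#S\le D_{l+k}/D_l$, the result follows from \eqref{ramcoll}.
\end{proof}

\begin{cor}\label{run}
For every $A>0$, there are $l_0$ and $m$ such that $f^{m*}x_{l_0}$ is irreducible over $L_{l_0}$ and $d^m\ge A\big(1+\delta(L_{l_0})+h(x_{l_0})\big)$.
\end{cor}

\begin{proof}
If $\rho_l>0$, then $D_{l+1}\ge2D_l$. By \eqref{tower} and Proposition \ref{growth}, this gives
\begin{equation}\label{deltabound}
\delta(L_n)\le C(1+\log D_n).
\end{equation}
By \eqref{tower} and Proposition \ref{ramifies}, $\sum\rho_l$ diverges and $D_l\to\infty$. The $i$-th index with $\rho_l>0$ has $D_l\ge2^{i-1}$. As $\sum i^{-2}$ converges, there are arbitrarily large $l$ with $\rho_l\ge(\log D_l)^{-2}$.

Take such an $l$, and let $k$ be the largest integer with $d^{6k}<D_l$. Let $\sigma$ be the number of indices $n\in[l,l+k)$ with $D_{n+1}<dD_n$. Proposition \ref{growth} gives
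\[(1-1/d)^\sigma\ge d^{-k}D_{l+k}/D_l\ge C^{-1}(\log D_l)^{-2},\]
so $\sigma\le C\log\log D_l$. The interval $[l,l+k)$ therefore contains $m$ consecutive indices $l_0,\dots,l_0+m-1$ with $D_{n+1}=dD_n$, where
\[m\ge\frac{k-\sigma}{\sigma+1}\ge\frac{\log D_l}{C\log\log D_l}.\]
Then $f^{m*}x_{l_0}$ is irreducible over $L_{l_0}$. On the other hand $D_{l_0}\le D_l^2$, so \eqref{deltabound} gives $1+\delta(L_{l_0})+h(x_{l_0})\le C\log D_l$. It remains to take $l$ large.
\end{proof}

\section{Persistence of irreducibility}\label{secpersist}

\subsection{Monodromy around points of positive height}

Call a component $X$ of $X_k$ \emph{active} if $s(X)>0$. Some components may fail to be active, but the active ones are enough for our purpose.

\begin{lem}\label{chain}
There is $k\in[1,2d]$ with the following property. Suppose that $x\in\Pj^1(\Kb)$ is not postcritical, and that $y,y'\in f^{-k}(x)$ satisfy $f(y)=f(y')$. Then $y$ and $y'$ are joined by a finite chain in $f^{-k}(x)$ whose consecutive pairs lie on active components of $X_k$.
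\end{lem}

\begin{proof}
Embed $\Kb$ in $\C$, so that $f$ becomes a single complex rational map. Let $V$ be the set of critical values of $f^{2d}$. Let $H$ be the normal subgroup of $\pi_1(\Pj^1(\C)\setminus V,x)$ generated by the loops around the points $a\in V$ with $\hh(a)>0$. For $0\le i\le2d$, let $a_i$ be the number of $H$-orbits in $f^{-i}(x)$. It does not depend on $x$.

Since $H$ is normal, its orbits define a factorization $f^i=A_i\circ B_i$. Here $A_i$ has degree $a_i$ and is unramified above the points of $V$ of positive height. Let $c$ be a critical point with $\hh(c)>0$, given by Lemma \ref{active}. For $i\ge1$ and $q\in f^{-(i-1)}(c)$,
\[\deg_qB_i-1=\deg_qf^i-1\ge\deg_qf^{i-1}.\]
Summing over $q$ and using Riemann--Hurwitz, we get $d^{i-1}\le2\deg B_i-2$. Thus $a_i<2d$.

The map $f$ sends $H$-orbits onto $H$-orbits, so $1=a_0\le a_1\le\dots\le a_{2d}<2d$. Hence $a_k=a_{k-1}$ for some $k$. Every $H$-orbit in $f^{-k}(x)$ is then the full preimage of an orbit in $f^{-(k-1)}(x)$. In particular $y'\in Hy$.

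Finally, let $\sigma$ be a loop which follows a path towards a point $a\in V$ of positive height, turns once around $a$, and comes back. Suppose that $\sigma z\ne z$ for some $z\in f^{-k}(x)$. Continued along the path, the pair $(z,\sigma z)$ reaches a branch of $X_k$ centred at a point $(q,q)$ with $f^k(q)=a$. So this pair lies on an active component. Such loops generate $H$.
\end{proof}

\subsection{Most crossings are simple}

We use the following case of Yamanoi's theorem \cite[Theorem 2]{Ya}.

\begin{thm}[Yamanoi]\label{yam}
For each $\kappa\ge3$ there is a constant $C(\kappa)$ with the following property. If $u,b_1,\dots,b_\kappa$ are distinct rational functions on a compact Riemann surface $Z$ of genus $g_Z$, then
\[(\kappa-3)\deg u\le\sum_{i=1}^\kappa\#\{z\in Z:u(z)=b_i(z)\}+C(\kappa)\big(\max_i\deg b_i+g_Z+1\big).\]
\end{thm}

In this subsection and the next, $L$ and $\beta$ are as in Theorem \ref{criterion}, and $\Lambda=1+\delta(L)+h(\beta)$. No constant depends on $L$ or $\beta$.

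\begin{lem}\label{simple}
Let $a\in\Pj^1(K)$ be postcritical and let $\eps>0$. There is $A_1>0$ with the following property. Suppose that $d^n\ge A_1\Lambda$ and that $f^{n*}\beta$ is irreducible over $L$. Let $x\in f^{-n}(\beta)$. Then at least $(\hh(a)-\eps)[L(x):K]$ places $w\nmid\Sigma$ of $L(x)$ satisfy $i_w(x,a)=1$.
\end{lem}

\begin{proof}
Choose $j$ such that $\kappa=d^j\ge3$ and $6\hh(a)/\kappa\le\eps/2$. In this proof $C$ may also depend on $a$ and $j$. We take $A_1\ge d^j$, so that $n\ge j$. As $\beta$ is not postcritical, its preimages $b_1,\dots,b_\kappa$ under $f^j$ are distinct, and they differ from $u=f^{n-j}(a)$. Put $L'=L(b_1,\dots,b_\kappa)$.

Let $\mathcal E$ be the set of places of $L$ which lie above $\Sigma$, or at which $\beta$ has the same reduction as a critical value of $f^j$. By \eqref{bezout}, $\#\mathcal E\le C\Lambda[L:K]$. Outside $\mathcal E$ the $b_i$ have distinct reductions, so $L'/L$ is unramified there. Hence $\delta(L')\le C\Lambda$ and $g_{L'}+1\le C\Lambda[L':K]$. Also $h(b_i)\le C\Lambda$.

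Apply Theorem \ref{yam} on the curve of $L'$, after a constant change of coordinate if one of the points is $\infty$. The places above $\mathcal E$ contribute at most $C\Lambda[L':K]$ to the sum. Any other place is counted at most once, and only if it lies above a place $v$ of $L$ with $i_v(f^n(a),\beta)>0$. The number $n_1$ of such places $v\notin\mathcal E$ therefore satisfies
\[\frac{n_1}{[L:K]}\ge(\kappa-3)h(u)-C\Lambda\ge\Big(1-\frac3\kappa\Big)d^n\hh(a)-C\Lambda.\]
By \eqref{bezout}, the sum $n_2$ of all the $i_v(f^n(a),\beta)$ is at most $[L:K](d^n\hh(a)+C\Lambda)$. At least $2n_1-n_2$ places $v\notin\mathcal E$ have $i_v(f^n(a),\beta)=1$. If $A_1$ is large, this number is at least $[L:K]\,d^n(\hh(a)-\eps)$.

Let $v$ be such a place, and let $\tilde\beta$ be a lift of $\beta$ of norm one at $v$. By good reduction, the form $F^n(Y)\wedge\tilde\beta$ has norm one. It is irreducible over $L$. Factoring it over $\Kb$ and evaluating at $a$ gives
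\[\sum_{w|v}i_w(x,a)=i_v(f^n(a),\beta)=1,\]
where $w$ runs over places of $L(x)$. So some $w|v$ has $i_w(x,a)=1$. We conclude because $[L(x):K]=d^n[L:K]$.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}\label{sscrit}

By induction, it suffices to show that $f^{(m+1)*}\beta$ is irreducible over $L$. Fix $k$ as in Lemma \ref{chain}, and let $\VV\subset\Pj^1(K)$ be the set of critical values of $f^k$. Enlarge $\Sigma$ so that distinct points of $\VV$, and distinct points of $f^{-k}(\VV)$, have distinct reductions at all places $w\nmid\Sigma$. Let $\eps>0$ be such that
\begin{equation}\label{epschoice}
3d^{2k}\eps<s(X)\quad\text{for every active component $X$ of $X_k$.}
\end{equation}

Put $n=m+1-k$, choose $x\in f^{-n}(\beta)$, and set $L_x=L(x)$. Since $n\le m$, the divisor $f^{n*}\beta$ is irreducible over $L$. The point $x$ is not postcritical, so $X_k$ is \'etale above it. Let $\mathcal P$ be the set of ordered pairs of distinct points of $f^{-k}(x)$. Each $P\in\mathcal P$ lies on exactly one component $X_P$ of $X_k$, and a component $X$ contains $d^kn_X$ such pairs. Therefore
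\begin{equation}\label{total}
\sum_{P\in\mathcal P}s(X_P)=d^k\sum_q(e_q-1)\hh(q)=\sum_q(e_q-1)\hh(f^k(q)),
\end{equation}
where $q$ runs over the critical points of $f^k$.

\smallskip
\noindent\textbf{Upper bound.} Every $y\in f^{-k}(x)$ satisfies $[K(y):K]\ge d^n$ and $\hh(y)\le C\Lambda d^{-n}$. Apply Proposition \ref{collide}, choosing first $t$ large and then $A$ large. This gives
\begin{equation}\label{upper}
N(P)\le s(X_P)+\eps\qquad\text{for all }P\in\mathcal P.
\end{equation}

\noindent\textbf{Lower bound.} For $a\in\VV$, let $S_a$ be the set of places $w\nmid\Sigma$ of $L_x$ with $i_w(x,a)=1$. These sets are disjoint. For $A$ large, Lemma \ref{simple} gives $\#S_a\ge(\hh(a)-\eps)[L_x:K]$.

Fix $w\in S_a$ and an extension of $w$ to $\Kb$. The points $q\in f^{-k}(a)$ have distinct reductions, so they are fixed by inertia and are rational over the completion of $L_x$. In integral coordinates centred at $q$ and $a$, the map $f^k$ is $z^{e_q}$ times a unit power series, and the coordinate of $x$ is a uniformizer. The equation $f^k(y)=x$ is thus Eisenstein near $q$.

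It follows that $f^{-k}(x)$ splits into clusters, one for each $q$, according to reduction. The cluster of $q$ has $e_q$ points. They are conjugate over $L_x$, and their coordinates have valuation $1/e_q$. The ordered pairs in this cluster therefore contribute at least $e_q-1$ to the sum of the $i_w(P)$, where valuations are normalized on $L_x$.

Let $N'(P)\le N(P)$ be the part of $N(P)$ coming from places above $\bigcup_aS_a$. By the above and \eqref{total},
\begin{equation}\label{lower}
\sum_{P\in\mathcal P}N'(P)\ge\sum_q(e_q-1)\big(\hh(f^k(q))-\eps\big)\ge\sum_{P\in\mathcal P}s(X_P)-2d^k\eps.
\end{equation}

\noindent\textbf{Conclusion.} Since $\#\mathcal P\le d^{2k}$, the bounds \eqref{upper} and \eqref{lower} give $N'(P)\ge s(X_P)-3d^{2k}\eps$ for each $P$. If $X_P$ is active, then $N'(P)>0$ by \eqref{epschoice}. The two points of $P$ then belong to the same cluster at some place, so they are conjugate over $L_x$.

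By Lemma \ref{chain}, any two points of $f^{-k}(x)$ with the same image under $f$ are conjugate over $L_x$. For $y\in f^{-k}(x)$, this shows that $[L(y):L(f(y))]=d$. As $[L(f(y)):L]=d^m$, the divisor $f^{(m+1)*}\beta$ is irreducible. \qed

\subsection{Proof of Theorem \ref{main}}

The equivalence of (B), (C) and (D) is elementary and holds over any field of characteristic zero. Form the tree whose vertices at level $n$ are the irreducible factors of $f^{n*}\alpha$, repeated according to multiplicity. The children of a vertex are the factors of its pull-back.

If (B) holds, then beyond some level each vertex has a single child, whose degree is $d$ times larger. This gives (C) and (D). Clearly (C) implies (B). If (B) fails, there is a ray each of whose vertices has an unbounded number of descendants per level. This ray branches infinitely often, and a backward orbit which follows it violates (D).

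If $\alpha$ has period $p$, then $f^{(n+p)*}\alpha-f^{n*}\alpha$ is effective and non-zero for every $n$. So (B) implies (A).

Assume (A). By Proposition \ref{reduce}, it is enough to prove (B) when $K=\Qb(B)$. We may also pass to a finite extension, since this can only increase the number of factors. The orbit of each critical point meets $\alpha$ at most once. So for $n_0$ large, no point of $f^{-n_0}(\alpha)$ is postcritical, and none is periodic. It suffices to prove (B) for each of these points, over a field containing them and the critical points.

We are now in the setting of Subsection \ref{notation}. Given a backward orbit, apply Corollary \ref{run} with the constant $A$ of Theorem \ref{criterion}. That theorem, with $L=L_{l_0}$ and $\beta=x_{l_0}$, gives $D_{n+1}=dD_n$ for all $n\ge l_0$. This is (D), and (B) follows. \qed

\section{Latt\`es maps}\label{seclattes}

Let $K=\kk(B)$, with $\kk$ algebraically closed of characteristic zero, and let $f$ be a non-isotrivial Latt\`es map. Eventual stability is unaffected by finite extensions. After such an extension, $f$ is the quotient by $\pi:E\to E/\pm1$ of a map $\varphi(Q)=mQ+Q_1$, where $E$ is a non-isotrivial elliptic curve, $m\in\Z$, $|m|\ge2$ and $2Q_1=0$; see \cite{Mi}. We may assume that $E(K)$ contains a fixed point $P_0$ of $\varphi$ and a point $P$ with $\pi(P)=\alpha$. This case belongs to classical Kummer theory, as in \cite{Ri}.

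\begin{prop}\label{lattes}
The pair $(f,\alpha)$ is eventually stable if and only if the order of $R=P-P_0$ is infinite or divisible by every prime factor of $m$.
\end{prop}

\begin{proof}
The map $\pi:\varphi^{-n}(P)\to f^{-n}(\alpha)$ is onto, Galois equivariant and at most two to one. The multiplicities in $f^{n*}\alpha$ are at most $2$. So it suffices to count Galois orbits on $\{Q:m^nQ=R\}$.

By Igusa \cite{Ig}, the Galois group acts on $\mathcal T=\prod_{p|m}T_pE$ through an open subgroup $\Gamma$ of $\prod_{p|m}\mathrm{SL}_2(\Z_p)$. After a finite extension, $\Gamma=\prod\Gamma_p$.

Suppose that $R$ is torsion, and decompose $Q$ into primary parts. The part prime to $m$ is uniquely determined. If a prime $p|m$ does not divide the order of $R$, the $p$-part of $Q$ takes at least $n+1$ different orders, so the number of orbits is unbounded. Otherwise each $p$-part has a prescribed order. As $\mathrm{SL}_2(\Z_p)$ is transitive on the points of that order, the number of orbits is at most the index of $\Gamma$.

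Suppose that $R$ has infinite order. A compatible system of $m^n$-th roots of $R$ defines a Kummer cocycle with values in $\mathcal T$. On the subgroup acting trivially on $\mathcal T$, its image is a closed $\Gamma$-stable subgroup $\Theta=\prod\Theta_p$. Each $\Theta_p$ is open or zero.

If $\Theta_p=0$, the $p$-part of the cocycle comes from $H^1(\Gamma,T_pE)$. We have $H^1(\Gamma,T_pE\otimes\Q)=0$, by inflation-restriction, Lazard's comparison with Lie algebra cohomology \cite{La}, and Whitehead's lemma. A non-zero multiple of $R$ is then infinitely $p$-divisible in $E(K)$. This is impossible, because $E(K)$ is finitely generated by the Lang--N\'eron theorem. So $\Theta$ is open, and there are at most $[\mathcal T:\Theta]$ orbits.
\end{proof}

\appendix
\section{Specializations}

\begin{lem}\label{nonperiodic}
Let $V$ be an irreducible variety over $\Qb$, and let $f:V\to\Rat_d$ and $\alpha:V\to\Pj^1$ be morphisms. Suppose that $\alpha$ is not periodic at the generic point. Then the points $b\in V(\Qb)$ at which $\alpha(b)$ is not periodic are dense in $V(\C)$ for the usual topology.
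\end{lem}

\begin{proof}
We may assume that $V$ is affine and that $f$ has a lift with regular coefficients and invertible resultant. Let $\tau:V\to\mathbb A^r$ be a Noether normalization. For some integer $N_0\ge2$, these coefficients and the inverse of the resultant are integral over $\Z[1/N_0][\tau]$.

The points $b$ with $\tau(b)\in\Z[\sqrt{-1},1/N_0]^r$ are dense in $V(\C)$. They have bounded degree over $\Q$, and $f_b$ has good reduction at all primes not dividing $N_0$. By Morton and Silverman \cite{MS}, good reduction at two primes $\mathfrak p,\mathfrak q$ of different residue characteristics bounds the period of a rational periodic point by $(N\mathfrak p^2-1)(N\mathfrak q^2-1)$. So those of our points $b$ at which $\alpha(b)$ is periodic lie in a proper closed subvariety of $V$.
\end{proof}

\begin{prop}\label{reduce}
If the implication {\rm(A)}$\Rightarrow${\rm(B)} holds over all fields $\Qb(B)$, with $\kk=\Qb$, then it holds in general.
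\end{prop}

\begin{proof}
The moduli space of rational maps of degree $d$ is an affine variety over $\Q$; see \cite[Chapter 4]{Si}. As $f$ is not isotrivial, one of its coordinates $\eta\in K$ is transcendental over $\kk$. Complete $\eta$ to a transcendence basis, adjoin the other elements to $\kk$, and extend the constants to the algebraic closure. This can only increase the number of factors. So we may assume that $K=\kk(B)$ with $\kk$ algebraically closed.

Spread $B$ out to a smooth projective family of connected curves $\mathfrak B\to S$ over $\Qb$, with $\Qb(S)\subset\kk$, such that $f$ and $\alpha$ are morphisms on a dense open set $V\subset\mathfrak B$. The flexible Latt\`es maps form an algebraic curve in moduli space. Shrink $V$ so that no $f_b$ lies on this curve and the derivative of $\eta$ along the fibres does not vanish.

Lemma \ref{nonperiodic} gives $b\in V(\Qb)$ with $\alpha(b)$ not periodic. Let $s\in S$ be its image. Over $\Qb(\mathfrak B_s)$, the specialized map $f_s$ has degree $d$ and is neither isotrivial nor Latt\`es, and $\alpha_s$ is not periodic. So $(f_s,\alpha_s)$ is eventually stable.

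Extend evaluation at $s$ to a $\Qb$-valued place of $\kk$, with valuation ring $\mathcal O$. The local ring of $\mathfrak B\times_S\operatorname{Spec}\mathcal O$ at the generic point of the special fibre is a valuation ring of $K$ with residue field $\Qb(\mathfrak B_s)$. By Gauss's lemma, any factorization of $f^{n*}\alpha$ over $K$ reduces to a factorization of $f_s^{n*}\alpha_s$ with the same degrees. Hence $(f,\alpha)$ is eventually stable.
\end{proof}

\end{document}
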